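\documentclass[a4paper,10pt,reqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\bA}{\mathbf A}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\osc}{osc}
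\DeclareMathOperator{\dv}{div}

\title{Anomalous Dissipation of a Passive Scalar\\ Transported by General Rough White Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A transport noise that models turbulence should dissipate a passive scalar at a rate independent of the molecular diffusivity $\kappa$. For a fixed noise, this is known for statistically homogeneous models of Kraichnan type. We show that the phenomenon is general and that its threshold is the Sobolev space $H^1$. Consider a bounded, incompressible noise on $\T^d$ with some positive Sobolev regularity, satisfying a non-degeneracy condition that finitely many smooth modes can supply. If the points where its H\"older exponent is at most $h$ form a set of dimension greater than $d-2+2h$, then every mean free scalar decays exponentially, uniformly in $\kappa$. The dimension bound is optimal, and noises in $H^1$ conserve energy. No symmetry is assumed, finitely many Brownian motions suffice, and the only irregularity may be one vortex sheet in one vector field. We also give a necessary and sufficient condition for anomalous regularisation. Finally, for the vortex lattice of Butori, Mayorcas and Morlacchi with sharp-edged patches, we prove that homogenisation is strong and uniform in $\kappa$, so that the true dissipation converges to the eddy dissipation.
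\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns the limit $\kappa\to0$ in the stochastic advection--diffusion equation
\begin{equation}\label{eq:main}
 \mathrm d u_t=\sqrt2\sum_k\sigma_k\cdot\nabla u_t\circ\mathrm dW^k_t+\kappa\Delta u_t\dd t
 \qquad\text{on }\R_+\times\T^d,\quad d\ge2 .
\end{equation}
Here $\sigma=(\sigma_k)_k$ is a fixed finite or countable family of divergence free vector fields, and the $W^k$ are independent Brownian motions. The noise formally preserves the $L^2$ norm. We ask for which $\sigma$ the scalar nevertheless loses its energy at a rate independent of $\kappa$ (\emph{anomalous dissipation}), and for which $\sigma$ it gains regularity uniformly in $\kappa$ (\emph{anomalous regularisation}).

The first question underlies the use of \eqref{eq:main} as a model of eddy diffusion. In the scaling limits initiated by Galeati \cite{Gal20}, a noise of high frequency makes $u$ weakly close to the solution of a parabolic equation with increased diffusivity. With boundary layers in mind, this was extended to noises made of localised vortices in \cite{FGL22}. Butori, Mayorcas and Morlacchi \cite{BMM25}, whose work is our starting point, identify the limit for a lattice of such vortices and study its diffusivity for small $\kappa$. Their convergence is weak and holds at fixed $\kappa$, and they propose upgrading it to a statement of anomalous dissipation. Agresti \cite{Agr24} obtains actual loss of energy from a scaling limit, with a noise that changes with $\kappa$.

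For a fixed noise, the theory centres on Kraichnan's model \cite{Kra68}. Le Jan and Raimond \cite{LJR02} proved that its trajectories split, and Rowan \cite{Row24} proved exponential decay uniformly in $\kappa$. Sharp regularisation estimates are in \cite{GGM24,DGP25,Row25}, the last of which allows strongly anisotropic spectra, and nonlinear versions are in \cite{GLP26,LT26}. In these works the noise is statistically homogeneous. It is therefore equally rough at every point, and the separation of two particles is a Markov process by itself. Neither property holds for localised vortices or for a noise with frozen intermittency; see \cite{CT25} for a study of the latter in the physics literature. For velocities that are not white in time, anomalous dissipation is known for particular multiscale constructions, such as \cite{AV25,FM26}. Roughness alone is not enough there: large classes of rough autonomous random fields have well-posed transport equations \cite{BBDM26,CHR26}.

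Our first goal is to show that for non-degenerate white noise, roughness on a large enough set is enough, whatever its structure. Theorem~\ref{th:threshold} gives the optimal size of this set. It follows from a criterion, Theorem~\ref{th:criterion}, which detects roughness exceeding $H^1$ by only a power of a logarithm. Our second goal is to characterise anomalous regularisation, which we do in Theorem~\ref{th:regularisation}. Finally, Theorem~\ref{th:lattice} provides the upgrade proposed in \cite{BMM25} for patches with sharp edges. Compared with \cite{GGM24,DGP25,Row25}, we do not obtain sharp regularisation exponents, and some of the degenerate homogeneous noises of \cite{Row25} fall outside our assumptions.

As in \cite{Row24}, we work with the equation for the two-point function. The difficulty is that the rough part of the noise may have rank one and may be singular only on a null set. It then gives no pointwise improvement of ellipticity. The main new step, Proposition~\ref{prop:hardy}, is a Hardy-type inequality that holds nevertheless. Its proof borrows from Furstenberg's criterion \cite{Fur63}, and from its quantitative form in \cite{BBPS22}, the principle that slow separation produces an almost invariant distribution of directions. We combine this with a commutator estimate of DiPerna--Lions type \cite{DL89} and a G\aa rding inequality. The outcome is a converse to the DiPerna--Lions theory: if particles separate slowly, then the noise obeys an $H^1$ bound.

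Section~\ref{sec:setting} contains the assumptions and results. The Hardy inequality is proved in Section~\ref{sec:hardy} and applied in Section~\ref{sec:limit}. Section~\ref{sec:threshold} treats the threshold and its sharpness, and Section~\ref{sec:lattice} treats the vortex lattice.

\subsection{Notation and Preliminaries}
\begin{itemize}
\item $\T^d=\R^d/\Z^d$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and product of $L^2$ with respect to Lebesgue measure, and $L^2_0$ for the mean free functions.
\item A family of vector fields is regarded as one $\ell^2$-valued map, so that $|\sigma|^2=\sum_k|\sigma_k|^2$. Our conventions are $(\nabla b)z=(z\cdot\nabla)b$ and $(e\otimes\xi)z=(\xi\cdot z)e$.
\item Increments, averages and oscillations are denoted by
\[
\delta_zf(x)=f(x+z)-f(x),\quad [f]_\rho(x)=\fint_{B_\rho(x)}f,\quad
\osc_\rho f(x)=\Big(\fint_{B_\rho(x)}\big|f-[f]_\rho(x)\big|^2\Big)^{1/2}.
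\]
\item $\phi_r=r^{-d}\phi(\cdot/r)$ is a smooth, even, non-negative mollifier supported in $B_{r/2}$, and $f_\eps=|B_\eps|^{-1}\one_{B_\eps}$. The smooth radial cutoff $\zeta_R=\zeta(\cdot/R)$ takes values in $[0,1]$, equals $1$ on $B_{R/2}$ and is supported in $B_R$.
\item We always take $\kappa\in(0,1]$. Constants $C$, and those hidden in $\lesssim$, may depend on $d$, on $\sigma$ and on the measure $\mu$ introduced below. They never depend on $\kappa$ or on the initial datum.
\end{itemize}

\subsection{Elements of Elliptic Theory}
Let $s\in(0,2]$. A probability measure $\mu$ on $\T^n$ is called \emph{$s$-admissible} if $\mu(B_r(x))\le Cr^{n-2+s}$ for all $x$ and all $r\le1$. The next two lemmas are versions of classical inequalities, and are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:trace}
Let $\mu$ be $s$-admissible on $\T^n$. For Lipschitz $w$, Borel $E$ and $0<\rho\le1/4$,
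\begin{align}
\int|w-[w]_\rho|^2\dd\mu&\lesssim\rho^s\|\nabla w\|^2,\label{eq:tr1}\\
\int w^2\dd\mu&\lesssim\rho^s\|\nabla w\|^2+\rho^{s-2}\|w\|^2,\label{eq:tr2}\\
\int_Ew^2\dd\mu&\lesssim\mu(E)^{s/(s+n)}\|w\|_{H^1}^2.\label{eq:tr3}
\end{align}
\end{lemma}
By density, functions in $H^1$ have traces in $L^2(\mu)$ that obey the same bounds. Taking traces commutes with the truncations $w\mapsto(w-\ell)_+$.

\begin{lemma}\label{lem:garding}
Let $x\mapsto Q_x$ be a Lipschitz map from $\T^d$ to the non-negative quadratic forms on $\R^{d\times d}$, with $|Q_x|\le C$. Let $\eta\in(0,1]$, and let $E$ be a Borel set on which $Q_x(e\otimes\xi)\ge\eta|e|^2|\xi|^2$ for all $e,\xi\in\R^d$. Then every $C^1$ family $b=(b_k)_k$ of vector fields satisfies
\[
\int_E|\nabla b|^2\lesssim\eta^{-1}\int\sum_kQ_x(\nabla b_k(x))\dd x+\eta^{-3}\|b\|_{L^\infty}^2\int|\nabla Q|^2 .
\]
\end{lemma}

We also use the De Giorgi--Nash--Moser estimates. Let $M$ be a bounded, measurable, symmetric and uniformly elliptic matrix field on a connected open set $\Omega$. Let $\Omega'\Subset\Omega$ and $0\le K\in H^1(\Omega)$. Then
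\begin{equation}\label{eq:moser}
\dv(M\nabla K)\ge0\ \Rightarrow\ \|K\|_{H^1(\Omega')}\le C\|K\|_{L^1(\Omega)},\qquad
\dv(M\nabla K)=K\ \Rightarrow\ \sup_{\Omega'}K\le C\inf_{\Omega'}K,
\end{equation}
where $C$ depends only on the sets and on the ellipticity bounds. The first statement combines \cite[Thm.~4.1]{HL} with Caccioppoli's inequality, and the second is \cite[Cor.~8.21]{GT}. On $\T^d$, the semigroup generated by $\dv(M\nabla\,\cdot\,)$ maps $L^1$ to $L^\infty$ with norm at most $Ct^{-d/2}$ for $t\le1$ \cite{Nas58}.

\section{Setting}\label{sec:setting}
\subsection{Assumptions on the Noise}
The following is assumed throughout.
\begin{equation}\label{A1}
\sigma\in L^\infty\cap H^\beta(\T^d;\ell^2)\text{ for some }\beta\in(0,1],\qquad\dv\sigma_k=0\text{ for all }k.\tag{A1}
\end{equation}
The noise is \emph{non-degenerate} if there are $\lambda>0$ and $r_0\in(0,1/4]$ such that, for almost all $(x,z)$ with $|z|<r_0$,
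\begin{equation}\label{A2}
\sum_k\big|\sigma_k(x)\cdot p+\delta_z\sigma_k(x)\cdot q\big|^2\ge\lambda\big(|p|^2+|z|^2|q|^2\big)\qquad\text{for all }p,q\in\R^d.\tag{A2}
\end{equation}

\begin{remark}\label{rem:A2}
Condition \eqref{A2} asks only for the ellipticity of a smooth noise, and it is preserved when further fields are added to the family. By compactness, it holds if for each $x$ there are finitely many $\sigma_k$, of class $C^1$ near $x$, such that the vectors $(\sigma_k(x),\nabla\sigma_k(x)e)$ span $\R^{2d}$ for every unit vector $e$.

One example consists of the fields $v\cos(2\pi m\cdot x)$ and $v\sin(2\pi m\cdot x)$, with arbitrarily small amplitude, where $m\in\Z^d$, $0<|m|^2\le2$, and $v$ runs over a basis of $m^\perp$. Indeed, if $(p,q)$ is orthogonal to all the above vectors, then $p$ is parallel to every such $m$, and $q$ is parallel to every such $m$ with $m\cdot e\ne0$. Hence $p=q=0$. We call these fields the \emph{low modes}. Some non-degeneracy is needed for our results, since a single shear $(f(x_2),0)$ does not act on functions of $x_2$.
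\end{remark}

\subsection{Solution Concept and Basic Properties}
Put $A=\sum_k\sigma_k\otimes\sigma_k$ and $\cL=\dv((\kappa I+A)\nabla\,\cdot\,)$. As in \cite{BMM25}, equation \eqref{eq:main} is understood in its It\^o form
\[
\mathrm du_t=\cL u_t\dd t+\sqrt2\sum_k\sigma_k\cdot\nabla u_t\dd W^k_t .
\]
This equation is coercive. For each deterministic $u_0\in L^2$, the variational theory \cite[Thms.~4.2.4--4.2.5]{LR15} gives a unique adapted solution $u=u^\kappa$ with paths in $C([0,T];L^2)\cap L^2(0,T;H^1)$ for all $T$. Almost surely,
\begin{equation}\label{eq:energy}
\|u_t\|^2+2\kappa\int_0^t\|\nabla u_{t'}\|^2\dd t'=\|u_0\|^2 .
\end{equation}

\begin{definition}
The noise is \emph{dissipative} if there is $C$ such that
\begin{equation}\label{eq:diss}
\EE\|u^\kappa_t\|^2\le Ce^{-t/C}\|u_0\|^2\qquad\text{for all }\kappa\in(0,1],\ t\ge0,\ u_0\in L^2_0 .
\end{equation}
It is \emph{conservative} if $\EE\|u^\kappa_t\|^2\to\|u_0\|^2$ as $\kappa\to0$, for all $t$ and all $u_0\in L^2$. It is \emph{regularising} if there are $\alpha'>0$ and $C$ such that
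\begin{equation}\label{eq:reg}
\int_0^1\EE\|u_t^\kappa\|_{H^{\alpha'}}^2\dd t\le C\|u_0\|^2\qquad\text{for all }\kappa\in(0,1],\ u_0\in L^2 .
\end{equation}
\end{definition}

We describe a pair of points either by $(x,y)$ or by $(x,z)$, where $z=y-x$. With $X_k=\sigma_k(x)\cdot\nabla_x+\sigma_k(y)\cdot\nabla_y$, the two-point Dirichlet form on $H^1(\T^{2d})$ is
\[
\cE(F,G)=\iint\Big(\sum_kX_kF\,X_kG+\kappa\nabla_{x,y}F\cdot\nabla_{x,y}G\Big)\dd x\dd y .
\]
We put $\cE_1=\cE+\langle\cdot,\cdot\rangle$ and $\cE_1(G)=\cE_1(G,G)$. The associated symmetric Markov semigroup is $P_t$. In the variables $(x,z)$ we have $\cE(F,G)=\iint\bA\nabla F\cdot\nabla G$, where
\begin{equation}\label{eq:bA}
\bA(p,q)\cdot(p,q)=\sum_k|\sigma_k(x)\cdot p+\delta_z\sigma_k(x)\cdot q|^2+\kappa\big(|p-q|^2+|q|^2\big).
\end{equation}
On $\T^{2d}$, the functions $f_\eps$ and $\zeta_R$ are always functions of $z$. If $\varphi$ depends on $x$ alone, incompressibility gives
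\begin{equation}\label{eq:marginal}
\cE(\varphi,G)=\Big\langle(\kappa I+A)\nabla\varphi,\nabla\!\int G(\cdot,y)\dd y\Big\rangle .
\end{equation}
Thus $P_t$ acts as $e^{t\cL}$ on functions of $x$ alone, and likewise on functions of $y$ alone. The identity in the next lemma is a form of the fluctuation--dissipation relation of \cite{DE17}.

\begin{lemma}\label{lem:twopoint}
We have $\EE[u_t\otimes u_t]=P_t(u_0\otimes u_0)$, and for $t,t'\ge0$,
\begin{equation}\label{eq:fdr}
\frac12\,\EE\iint P_{t'}f_\eps\;|\delta_zu_t(x)|^2\dd x\dd z=\EE\|u_t\|^2-\EE\langle u_{t+t'},f_\eps*u_{t+t'}\rangle .
\end{equation}
If $u_0$ is bounded, then $\EE u_t^2\le e^{t\cL}(u_0^2)$ almost everywhere.
\end{lemma}
\begin{proof}
By \eqref{eq:energy}, $F_t=\EE[u_t\otimes u_t]$ lies in $C_tL^2\cap L^2_tH^1$. The covariation of $\langle u,\varphi_1\rangle$ and $\langle u,\varphi_2\rangle$ has density
\[
-\sum_k\big(\langle\sigma_k\cdot\nabla u,\varphi_1\rangle\langle u,\sigma_k\cdot\nabla\varphi_2\rangle+\langle u,\sigma_k\cdot\nabla\varphi_1\rangle\langle\sigma_k\cdot\nabla u,\varphi_2\rangle\big).
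\]
It\^o's formula therefore gives $\frac{\mathrm d}{\mathrm dt}\langle F_t,G\rangle=-\cE(F_t,G)$ for $G=\varphi_1\otimes\varphi_2$, and by density for all $G\in H^1$. So $F_t=P_tF_0$.

Both marginals of $P_{t'}f_\eps$ equal $1$, and $\langle P_{t'}f_\eps,F_t\rangle=\langle f_\eps,F_{t+t'}\rangle$. Expanding the square gives \eqref{eq:fdr}. Finally, apply $P_t$ to $2u_0(x)u_0(y)\le u_0(x)^2+u_0(y)^2$ and average both variables over the same ball. This yields $\EE[u_t]_\eps^2\le[e^{t\cL}(u_0^2)]_\eps$, and we let $\eps\to0$.
\end{proof}

\subsection{Discussion of the Roughness Condition}
Heuristically, two particles near $x$ at distance $\rho$ change their distance at the rate
\[
V_\rho(x)=\rho^{-2}\fint_{B_\rho}|\delta_z\sigma(x)|^2\dd z .
\]
Meanwhile $x$ diffuses, so $V_\rho$ need only be large on a set that a diffusion can find. We express this through
\[
\cQ_\rho(w)=\int\big(|\nabla w|^2+(1+V_\rho)w^2\big)\dd x,\qquad
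\Lambda_\mu(\rho)=\inf\Big\{\cQ_\rho(w):w\text{ Lipschitz},\ \int w^2\dd\mu=1\Big\}.
\]
For Lebesgue measure, $\Lambda_{\rm Leb}(\rho)$ is the first eigenvalue of $1-\Delta+V_\rho$. From $\delta_z(w\sigma)=w\,\delta_z\sigma+\sigma(\cdot+z)\,\delta_zw$ we get
\begin{equation}\label{eq:wsigma}
\fint_{B_\rho}\|\delta_z(w\sigma)\|^2\dd z\lesssim\rho^2\cQ_\rho(w).
\end{equation}
A more geometric description uses the upper pointwise H\"older exponent, in the $L^2$ sense, and its sublevel sets:
\[
h_\sigma(x)=\limsup_{\rho\to0}\frac{\log\osc_\rho\sigma(x)}{\log\rho},\qquad E_h=\{x\in\T^d:h_\sigma(x)\le h\}.
\]
Adding fields to the family can only enlarge $V_\rho$ and $E_h$.

\subsection{Main Results}
\begin{theorem}\label{th:threshold}
Assume \eqref{A1}.
\begin{enumerate}[label=\roman*)]
\item If \eqref{A2} holds and $\dim_HE_h>d-2+2h$ for some $h\in[0,1)$, then the noise is dissipative.
\item If $\sigma\in H^1$, then the noise is conservative.
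\item For every $h\in[0,1)$ with $d-2+2h>0$, there is a conservative noise satisfying \eqref{A1} and \eqref{A2} with $\dim_HE_h=d-2+2h$.
\end{enumerate}
\end{theorem}

For example, the low modes become dissipative after adding one field in $L^\infty\cap H^\beta$ that has exponent less than $1$ on a set of positive measure. They also become dissipative after adding one piecewise smooth field with a jump across a hypersurface, for which $\dim_HE_0=d-1$. In the second case all the fields are in $BV$. With integrable coefficients in place of $\dot W^k$, energy would be conserved by Ambrosio's theorem \cite{Amb04}.

In the Parisi--Frisch formalism \cite[Ch.~8]{Fri95}, the second order structure function has exponent $\inf_h(2h+d-\dim_HE_h)$. The hypothesis in i) says that this number is less than $2$, its value for $H^1$ fields. Part ii) is in the spirit of known renormalisation results for Sobolev noise, such as \cite{PS17}. Both parts follow from the next theorem.

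\begin{theorem}\label{th:criterion}
Assume \eqref{A1}.
\begin{enumerate}[label=\roman*)]
\item Suppose that \eqref{A2} holds and that, for some $s$-admissible measure $\mu$ on $\T^d$,
\begin{equation}\label{eq:rough}
\Lambda_\mu(\rho)\ge|\log\rho|^{200d/s}\qquad\text{for all small }\rho .
\end{equation}
Then the noise is dissipative.
\item Suppose that there are $\rho_n\to0$ and Lipschitz functions $w_n\to1$ in $H^1$ with $\cQ_{\rho_n}(w_n)=o(|\log\rho_n|)$. Then the noise is conservative.
\end{enumerate}
\end{theorem}
The power of the logarithm in \eqref{eq:rough} has not been optimised, and the two cases are not exhaustive. For regularisation there is no gap.

\begin{theorem}\label{th:regularisation}
Assume \eqref{A1} and \eqref{A2}. The noise is regularising if and only if there is $\alpha>0$ such that $\Lambda_{\rm Leb}(\rho)\ge\rho^{-\alpha}$ for all small $\rho$.
\end{theorem}
If $\sigma$ is Lipschitz on some ball, then $\Lambda_{\rm Leb}$ is bounded. The vortex sheet above is therefore dissipative but not regularising.

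We turn to the model of \cite{BMM25}. Let $d=2$, $c\ge3$ and $\gamma>0$, and take the stream function
\[
\psi(x)=(c^2-|x|^2)_+^{1+\gamma}.
\]
For an integer $N\ge3c$, the noise consists of the periodisations of the $N^2$ patches $(\nabla^\perp\psi)(Nx-k)$, $k\in\{0,\dots,N-1\}^2$. We call the solution $u^{N,\kappa}$. Here $A(x)=A^1(Nx)$ with $A^1=\sum_{k\in\Z^2}\nabla^\perp\psi(\cdot-k)^{\otimes2}$, and we shall see that $A^1$ is uniformly elliptic. The homogenised matrix of $\kappa I+A^1$ is symmetric and commutes with quarter turns. It is thus $C(c,\kappa)I$, with $C(c,\kappa)\ge C(c,0)>0$. Put $\bar u^\kappa_t=e^{tC(c,\kappa)\Delta}u_0$.

\begin{theorem}\label{th:lattice}
If $\gamma>1/2$, the lattice noise is conservative for every $N$. If $\gamma<1/2$, it is dissipative for every $N$, with a constant in \eqref{eq:diss} independent of $N$. In the latter case, for all $u_0\in L^2_0$ and $T>0$,
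\begin{gather}
\lim_{N\to\infty}\sup_{\kappa\in(0,1]}\int_0^T\EE\|u^{N,\kappa}_t-\bar u^\kappa_t\|^2\dd t=0,\label{eq:strong}\\
\lim_{N\to\infty}\sup_{\kappa\in(0,1]}\Big|\kappa\int_0^T\EE\|\nabla u_t^{N,\kappa}\|^2\dd t-C(c,\kappa)\int_0^T\|\nabla\bar u^\kappa_t\|^2\dd t\Big|=0 .\label{eq:eddy}
\end{gather}
\end{theorem}
The stream functions in \cite{BMM25} are smooth. For those, \eqref{eq:diss} fails at every fixed $N$ by Theorem~\ref{th:threshold} ii), so some loss of smoothness is necessary. We do not decide the case $\gamma=1/2$.

\section{A Hardy Inequality Near the Diagonal}\label{sec:hardy}
Fix an $s$-admissible measure $\mu$ on $\T^d$, and let $\nu=\mu(\mathrm dx)\dd z$. For $G=G(x,z)$ define
\[
D(x)^2=\int\Big(G^2+|\nabla_xG|^2+|z|^2|\nabla_zG|^2+\sum_k|\delta_z\sigma_k(x)\cdot\nabla_zG|^2\Big)\dd z,\qquad\cD(G)=\int D(x)^2\dd x .
\]
\begin{proposition}\label{prop:hardy}
Let $\theta=s/(36d+38)$, and let $\rho\le1/4$ satisfy $\Lambda_\mu(\rho)\ge1$. Every Lipschitz function $G$ that vanishes for $|z|\ge\rho^{2d/\beta}$ satisfies
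\[
\int G^2\dd\nu\lesssim\Lambda_\mu(\rho)^{-\theta}\,\cD(G).
\]
\end{proposition}

Throughout this section $r=\rho^{d/\beta}$ and $b=\phi_r*\sigma$, so that $G$ vanishes for $|z|\ge r^2$. Put $g(x)=\|G(x,\cdot)\|$. Until the last step of the proof we assume that $g\le1$. We shall use the elementary implication
\begin{equation}\label{eq:chain}
|f(x)-f(x')|\le\|G(x,\cdot)-G(x',\cdot)\|\ \text{ for all }x,x'\quad\Longrightarrow\quad|\nabla f|\le D\ \text{ a.e.}
\end{equation}

Let $\cX=H^d(\mathbb S^{d-1})$. We regard its elements as functions of $z$ that are homogeneous of degree zero. By Sobolev embedding, $|\chi|+|z||\nabla\chi|\lesssim\|\chi\|_\cX$. For a matrix $B$, define $T_x(B)\in\cX^*$ and a quadratic form $Q_x$ by
\[
T_x(B)\chi=\int G(x,z)^2\,Bz\cdot\nabla\chi(z)\dd z,\qquad Q_x(B)=\|T_x(B)\|_{\cX^*}^2+(\operatorname{tr}B)^2 .
\]
Thus $T_x(B)$ measures how fast the linear flow of $B$ changes the distribution of $z/|z|$ under $G(x,z)^2\dd z$. Since $g\le1$, we have $|Q_x|\lesssim1$, and \eqref{eq:chain} gives $|\nabla Q|\lesssim D$.

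\subsection{Controlling the Commutator}
\begin{lemma}\label{lem:commutator}
$\displaystyle\int\sum_kQ_x(\nabla b_k(x))\dd x\lesssim\cD(G)$.
\end{lemma}
\begin{proof}
The matrices $\nabla b_k$ have trace zero, so only $T_x$ matters. Write $m=G^2$, and fix $x$ and a sequence $(\chi_k)$ with $\sum_k\|\chi_k\|_\cX^2\le1$. With convolutions taken in $x$, decompose
\[
m\,(\nabla b)z=\underbrace{\phi_r*(m\,\delta_z\sigma)}_{J^1}-\underbrace{\big(\phi_r*(m\,\delta_z\sigma)-m\,\delta_zb\big)}_{J^2}+\underbrace{m\,\big((\nabla b)z-\delta_zb\big)}_{J^3}.
\]
We bound $I^i=|\sum_k\int J^i_k(x,z)\cdot\nabla\chi_k(z)\dd z|$ for $i=1,2,3$.

For almost every $x'$, the bounded field $z\mapsto\delta_z\sigma_k(x')$ is divergence free. Also $m(x',\cdot)\chi_k$ is compactly supported and belongs to $W^{1,1}$, because $d\ge2$. Hence
\[
\Big|\sum_k\int m(x',z)\,\delta_z\sigma_k(x')\cdot\nabla\chi_k\dd z\Big|=2\Big|\sum_k\int\chi_k\,G\,\delta_z\sigma_k\cdot\nabla_zG\dd z\Big|\lesssim D(x').
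\]
This gives $I^1\lesssim\phi_r*D(x)$.

For the second term we move the increment off $\sigma$. With $\Psi(x')=\phi_r(x-x')\,(m(x',z)-m(x,z))$,
\[
J^2(x,z)=\int\big(\Psi(x'-z)-\Psi(x')\big)\sigma(x')\dd x',\qquad\text{so}\qquad|J^2(x,z)|\le\|\sigma\|_{L^\infty}|z|\,\|\nabla\Psi\|_{L^1}.
\]
The factor $|z|$ cancels the singularity of $\nabla\chi_k$. Since $\int|\nabla_xm|\dd z\le2D$, we obtain for almost every $x$
\[
I^2\lesssim\int|y||\nabla\phi_r(y)|\int_0^1D(x-ty)\dd t\dd y+\phi_r*D(x).
\]

Finally, $|(\nabla b)z-\delta_zb|\lesssim r^{-2}|z|^2\le|z|$ on the support of $G$. So $I^3\lesssim g(x)^2\le D(x)$.

Take the supremum over $(\chi_k)$. We find that $(\sum_k\|T_x(\nabla b_k)\|_{\cX^*}^2)^{1/2}$ is bounded by the convolution of $D$ with a measure whose mass does not depend on $r$. Young's inequality concludes the proof.
\end{proof}

\subsection{Coercivity on Shears}
The form $Q_x$ need not be positive definite, since a distribution of directions can be invariant under rotations. However, it can be invariant under a shear only if it is concentrated on a hyperplane, and such concentration costs energy.

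\begin{lemma}\label{lem:shear}
For every $\tau\in(0,1/2]$ there is a Lipschitz function $w:\T^d\to[0,1]$ such that
\begin{gather}
\|w\|_{H^1}^2\lesssim\cD(G),\qquad\mu\{g=1\}\lesssim\int w^2\dd\mu+\tau^{s/2}\cD(G),\label{eq:good}\\
Q_x(e\otimes\xi)\gtrsim\tau^{6(d+1)}|e|^2|\xi|^2\qquad\text{for all }e,\xi\in\R^d,\text{ whenever }w(x)>0.\label{eq:LH}
\end{gather}
\end{lemma}
\begin{proof}
Write $\omega=z/|z|$ and set
\[
a(x)=\sup_{|\xi|=1}\big\|G(x,\cdot)\one_{\{|\xi\cdot\omega|<\tau\}}\big\|,\qquad w=\big(g-a-\tfrac12\big)_+ .
\]
By \eqref{eq:chain}, $|\nabla g|\le D$ and $|\nabla a|\le D$. Since $w\le g$, the first bound in \eqref{eq:good} follows.

Let $f(t)=\max(-\tau,\min(t,\tau))$. For a unit vector $\xi$, the Lipschitz field $Y(z)=|z|f(\xi\cdot\omega)\,\xi$ satisfies $|Y|\le\tau|z|$ and
\[
\dv Y=(\xi\cdot\omega)f(\xi\cdot\omega)+\big(1-(\xi\cdot\omega)^2\big)f'(\xi\cdot\omega)\ge\tfrac34\one_{\{|\xi\cdot\omega|<\tau\}}.
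\]
From $\int G^2\dv Y\dd z=-2\int G\,Y\cdot\nabla_zG\dd z$ we get $a^2\lesssim\tau D^2$. Now \eqref{eq:tr2} at radius $\sqrt\tau/4$ gives $\int a^2\dd\mu\lesssim\tau^{s/2}\cD(G)$. On $\{g=1\}$ we have $w+a\ge1/2$, which proves the second bound in \eqref{eq:good}.

Suppose that $w(x)>0$. Then $\int_{\{|\xi\cdot\omega|\ge\tau\}}G(x,z)^2\dd z\ge1/4$ for every unit vector $\xi$. First let $e$ and $\xi$ be orthonormal. Put $\omega_1=e\cdot\omega$, $\omega_2=\xi\cdot\omega$ and $\eps=\tau^3/16$, and take $\chi=\omega_1\omega_2(\omega_2^2+\eps^2)^{-1/2}$. Using $1-\omega_1^2\ge\omega_2^2$, we compute
\[
(\xi\cdot z)\,e\cdot\nabla\chi=\frac{\omega_2^2(1-\omega_1^2)}{(\omega_2^2+\eps^2)^{1/2}}-\frac{\eps^2\omega_1^2\omega_2^2}{(\omega_2^2+\eps^2)^{3/2}}\ge\frac{\tau^3}2\one_{\{|\omega_2|\ge\tau\}}-\eps .
\]
Therefore $T_x(e\otimes\xi)\chi\ge\tau^3/8-\eps=\eps$. As $\|\chi\|_\cX\lesssim\eps^{-d}$, we conclude that $\|T_x(e\otimes\xi)\|_{\cX^*}\gtrsim\tau^{3(d+1)}$.

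For arbitrary unit vectors, write $e=e'+(e\cdot\xi)\xi$ with $e'\perp\xi$. The trace term gives $|e\cdot\xi|\le Q_x(e\otimes\xi)^{1/2}$. By the orthogonal case,
\[
\tau^{3(d+1)}|e'|\lesssim\|T_x(e'\otimes\xi)\|_{\cX^*}\lesssim\|T_x(e\otimes\xi)\|_{\cX^*}+|e\cdot\xi|\lesssim Q_x(e\otimes\xi)^{1/2}.
\]
These two bounds give \eqref{eq:LH}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:hardy}}
Let $w$ be given by Lemma~\ref{lem:shear}. Apply Lemma~\ref{lem:garding} with $E=\{w>0\}$. By \eqref{eq:LH}, Lemma~\ref{lem:commutator} and $|\nabla Q|\lesssim D$,
\[
\int w^2|\nabla b|^2\lesssim\tau^{-18(d+1)}\cD(G).
\]
To pass from $b$ back to $\sigma$, write
\[
w\,\delta_z\sigma=\delta_z(wb)-b(\cdot+z)\,\delta_zw+w\,\delta_z(\sigma-b).
\]
By \eqref{A1}, $\|\sigma-b\|_{L^{2d}}\lesssim\|\sigma-b\|^{1/d}\lesssim r^{\beta/d}=\rho$. Since $H^1\subset L^{2d/(d-1)}$, it follows that $\|w\,\delta_z\sigma\|\lesssim\rho\,(\|w\nabla b\|+\|w\|_{H^1})$ for $|z|\le\rho$. Hence $\cQ_\rho(w)\lesssim\tau^{-18(d+1)}\cD(G)$. The definition of $\Lambda=\Lambda_\mu(\rho)$ and \eqref{eq:good} now give
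\[
\mu\{g=1\}\lesssim\big(\tau^{-18(d+1)}\Lambda^{-1}+\tau^{s/2}\big)\cD(G).
\]
With $\tau=\frac12\Lambda^{-1/(18d+19)}$, and since $s\le2$, this reads
\begin{equation}\label{eq:capacity}
\mu\{g=1\}\lesssim\Lambda^{-\theta}\cD(G).
\end{equation}

We remove the assumption $g\le1$ by Maz'ya's truncation method \cite{Maz11}. Let $\Upsilon:\R\to[0,1]$ be Lipschitz, equal to $1$ on $[1,2]$ and supported in $[1/2,4]$. For $j\in\Z$ put $G_j=\Upsilon(2^{-j}g)\,G/g$. Then $\|G_j(x,\cdot)\|\le1$, with equality where $2^j\le g\le2^{j+1}$. The multiplier depends only on $x$, and $|\nabla g|\le D$, so
\[
\cD(G_j)\lesssim4^{-j}\int_{\{2^{j-1}\le g\le2^{j+2}\}}D^2\dd x .
\]
Applying \eqref{eq:capacity} to each $G_j$, we obtain
\[
\int G^2\dd\nu\le\sum_j4^{j+1}\mu\{2^j\le g\le2^{j+1}\}\lesssim\Lambda^{-\theta}\sum_j4^j\cD(G_j)\lesssim\Lambda^{-\theta}\cD(G).
\]
This proves the proposition.\qed

\section{The Vanishing Diffusivity Limit}\label{sec:limit}
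In this section we assume \eqref{A2}, which implies $A\ge\lambda I$. Let $\cO=\T^d\times B_{r_0}$ in the variables $(x,z)$. Let $H^1_0(\cO)$ be the closure of $C_c^\infty(\cO)$ in $H^1$, with its elements extended by zero. The measure $\bar\nu=\frac12(\nu+\mathrm dx\dd z)$ is $s$-admissible on $\T^{2d}$. For $G\in H^1_0(\cO)$ and $R\le r_0$,
\begin{equation}\label{eq:basic}
\int G^2\dd\bar\nu\lesssim\cD(G)\lesssim\cE_1(G),\qquad\|(1-\zeta_R)G\|_{H^1}^2\lesssim R^{-2}\cE_1(G).
\end{equation}
The first inequality is \eqref{eq:tr2} for fixed $z$. For the other two, note that \eqref{eq:bA} controls $|p|^2+|z|^2|q|^2$ by \eqref{A2}. Since $\sigma$ is bounded, it then also controls $\sum_k|\delta_z\sigma_k\cdot q|^2$.

For $\tau\in(0,1]$ and $\eps<r_0$, let $K_{\tau,\eps}\in H^1_0(\cO)$ be the solution of
\begin{equation}\label{eq:K}
\langle K_{\tau,\eps},G\rangle+\tau\,\cE(K_{\tau,\eps},G)=\langle f_\eps,G\rangle\qquad\text{for all }G\in H^1_0(\cO).
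\end{equation}
This is the density of a pair started within distance $\eps$, killed on leaving $\cO$, and observed at an exponential time of mean $\tau$. The weak maximum principle gives
\begin{equation}\label{eq:comparison}
0\le K_{\tau,\eps}\le\int_0^\infty e^{-t}P_{\tau t}f_\eps\dd t,\qquad K_{\tau,\eps}\le\tau^{-1}K_{1,\eps}.
\end{equation}
The function $e(t)=\EE\|u_t\|^2$ is non-increasing. As $\eps\to0$, the right side of \eqref{eq:fdr} converges boundedly to $e(t)-e(t+t')$. The integral of this limit over $t\in[t_0,t_1]$ is at most $t'e(t_0)$. Thus \eqref{eq:comparison} implies
\begin{equation}\label{eq:budget}
\limsup_{\eps\to0}\int_{t_0}^{t_1}\EE\iint K_{\tau,\eps}\,|\delta_zu_t(x)|^2\dd x\dd z\dd t\le2\tau\,\EE\|u_{t_0}\|^2 .
\end{equation}
It remains to show that $K_{\tau,\eps}$ does not stay near the diagonal $\{z=0\}$.

\subsection{Escape from the Diagonal}
\begin{proposition}\label{prop:escape}
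Assume \eqref{eq:rough}. Then
\[
\sup_{\kappa,\eps}\int_{\{|z|<R\}}K_{1,\eps}\dd\nu\longrightarrow0\qquad\text{as }R\to0 .
\]
If $\Lambda_\mu(\rho)\ge\rho^{-\alpha}$ for some $\alpha>0$ and all small $\rho$, then the supremum is $O(R^{\alpha_1})$ for some $\alpha_1>0$.
\end{proposition}
\begin{proof}
\emph{Step 1: a Faber--Krahn inequality.} We claim that for small $v$,
\begin{equation}\label{eq:FK}
\int G^2\dd\nu\le\Phi(v)\,\cE_1(G)\qquad\text{whenever }G\in H^1_0(\cO)\text{ and }\bar\nu\{G\ne0\}\le v .
\end{equation}
Here $\Phi(v)=C|\log v|^{-3}$. Under the stronger hypothesis, $\Phi(v)$ is a constant times a positive power of $v$.

Let $R$ be small. By density, Proposition~\ref{prop:hardy} applies to $\zeta_RG$ with $\rho=R^{\beta/(2d)}$. Moreover $\cD(\zeta_RG)\lesssim\cD(G)+R^{-2}\iint_{\{|z|\ge R/2\}}G^2$. Therefore
\[
\int G^2\dd\nu\lesssim\Lambda_\mu(R^{\beta/(2d)})^{-\theta}\cE_1(G)+R^{-2}\int_{\{|z|\ge R/2\}}G^2\dd\bar\nu .
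\]
By \eqref{eq:tr3} for $(1-\zeta_{R/2})G$, and by \eqref{eq:basic}, the last term is at most $CR^{-4}v^{s/(s+2d)}\cE_1(G)$. Choose $R$ with $R^8=v^{s/(s+2d)}$. Since $200d\,\theta/s>3$, we obtain \eqref{eq:FK}.

\emph{Step 2: Stampacchia's iteration \cite{Sta65}.} Now let $R$ be as in the statement, and let $U\in H^1_0(\cO)$ solve
\[
\cE_1(U,G)=\int_{\{|z|<R\}}G\dd\nu\qquad\text{for all }G\in H^1_0(\cO).
\]
Then $\int_{\{|z|<R\}}K_{1,\eps}\dd\nu=\cE_1(U,K_{1,\eps})=\langle f_\eps,U\rangle$, so it suffices to bound $U$ from above. Testing with $U$ and using \eqref{eq:basic} gives $\int U^2\dd\bar\nu\lesssim R^d$. Hence $\bar\nu\{U>R^{d/4}\}\le v_0:=CR^{d/2}$.

Suppose that $\bar\nu\{U>\ell\}\le v\le v_0$ for some $\ell>0$, and let $G=(U-\ell)_+$. By \eqref{eq:FK},
\[
\cE_1(G)\le\cE_1(U,G)\le\int G\dd\nu\le\big(2v\,\Phi(v)\,\cE_1(G)\big)^{1/2}.
\]
So $\int G^2\dd\bar\nu\lesssim v\,\Phi(v)$ by \eqref{eq:basic}. Chebyshev's inequality then gives $\bar\nu\{U>\ell+C\Phi(v)^{1/2}\}\le v/2$. By induction, almost everywhere,
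\[
U\le R^{d/4}+C\sum_{j\ge0}\Phi(2^{-j}v_0)^{1/2}.
\]
The right side is $O(|\log R|^{-1/2})$ in general. Under the stronger hypothesis it is bounded by a constant times a positive power of $R$.
\end{proof}

\begin{proposition}\label{prop:lower}
Assume \eqref{eq:rough}. There are $R>0$ and $C$ such that $K_{1,\eps}\ge1/C$ on $S=\{R/4<|z|<2R\}$, for all $\kappa\in(0,1]$ and all $\eps<R/8$.
\end{proposition}
\begin{proof}
Write $K=K_{1,\eps}$. By Proposition~\ref{prop:escape}, fix $R\le r_0/4$ such that $\int\zeta_RK\dd\nu\le1/2$ for all $\kappa$ and $\eps$. Lemma~\ref{lem:trace} shows that $\mu\in H^{-1}(\T^d)$. The solution of $\varphi-\cL\varphi=\mu$ therefore satisfies $\|\varphi\|_{H^1}\lesssim1$ and $\int\varphi=1$. Regard it as a function of $x$ on $\T^{2d}$. By \eqref{eq:marginal}, $\cE_1(\varphi,G)=\int G\dd\nu$ for all $G\in H^1(\T^{2d})$. Testing \eqref{eq:K} with $\zeta_R\varphi$ gives
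\[
1=\cE_1(K,\zeta_R\varphi)=\int\zeta_RK\dd\nu+\iint\bA\nabla\zeta_R\cdot(\varphi\nabla K-K\nabla\varphi).
\]
It follows that $\|K\|_{H^1(\{R/2<|z|<R\})}\gtrsim1$. On the set $\{R/8<|z|<4R\}$ we have $\dv(\bA\nabla K)=K$. This set is connected, and $\bA$ is elliptic there uniformly in $\kappa$. The two estimates in \eqref{eq:moser} give $1\lesssim\|K\|_{L^1(S)}\lesssim\inf_SK$.
\end{proof}

\subsection{Anomalous Dissipation}
\begin{proof}[Proof of Theorem~\ref{th:criterion} i)]
Proposition~\ref{prop:lower} and \eqref{eq:budget} give, for every $t_0\ge0$,
\begin{equation}\label{eq:shell}
\int_{t_0}^\infty\EE\int_{\{R/4<|z|<2R\}}\|\delta_zu_t\|^2\dd z\dd t\lesssim\EE\|u_{t_0}\|^2 .
\end{equation}
For $\xi\in\R^d$ we have
\begin{equation}\label{eq:symbol}
\int_{\{R/4<|z|<2R\}}|e^{i\xi\cdot z}-1|^2\dd z\gtrsim\min(|\xi|,1)^2 .
\end{equation}
If $u_0$ is mean free, then so is $u_t$. By Plancherel's theorem, $I(t)=\int_t^\infty e(t')\dd t'$ then satisfies $I\le Ce=-CI'$. Hence $e(t+1)\le I(t)\le Ce^{-t/C}\|u_0\|^2$, which proves \eqref{eq:diss}.
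\end{proof}

\subsection{Anomalous Regularisation}
\begin{proof}[Proof of Theorem~\ref{th:regularisation}]
\emph{Sufficiency.} Let $\mu$ be Lebesgue measure, and let $K=K_{\tau,\eps}$ with $\tau$ and $\eps$ small. We first find $n$, independent of $\tau$, $\eps$ and $\kappa$, and a function $\tilde K$ with
\begin{equation}\label{eq:minorant}
0\le\tilde K\le K,\qquad\iint\tilde K\ge1-C\tau,\qquad\|\tilde K\|_{H^1}\lesssim\tau^{-n}.
\end{equation}
On $\{r_0/8<|z|<r_0\}$, the function $K$ is a subsolution of mass at most $1$. So $|\cE(K,\zeta_{r_0/2})|\lesssim1$ by \eqref{eq:moser}, and testing \eqref{eq:K} with $\zeta_{r_0/2}$ gives $\iint K\ge1-C\tau$. Let $R=\tau^{2/\alpha_1}$. By \eqref{eq:comparison} and Proposition~\ref{prop:escape}, the mass of $K$ in $\{|z|<R\}$ is $O(\tau)$.

For $M>0$, testing \eqref{eq:K} with $\min(K,M)$ gives $\cE_1(\min(K,M))\le M/\tau$. By \eqref{eq:basic}, the function $\tilde K=(1-\zeta_R)\min(K,M)$ satisfies $\|\tilde K\|_{H^1}^2\lesssim M/(\tau R^2)$. The embedding $H^1(\T^{2d})\subset L^{2d/(d-1)}$ then gives
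\[
\big|\{K>M,\ |z|>R\}\big|\lesssim(\tau R^2M)^{-d/(d-1)} .
\]
Integrating over the levels above $M$, we get $\iint_{\{|z|>R\}}(K-M)_+\lesssim(\tau R^2)^{-2}M^{-1/(d-1)}$. Taking for $M$ a large power of $1/\tau$ proves \eqref{eq:minorant}.

Now use the variables $(x,y)$. For $|\xi|=\tau^{n+1}$ put
\[
\pi(x)=\int\min\big(\tilde K(x,y),\tilde K(x+\xi,y)\big)\dd y .
\]
Then $0\le\pi\le1$ by \eqref{eq:comparison}, and $\int(1-\pi)\lesssim\tau$ by \eqref{eq:minorant}. Comparing both $u_t(x)$ and $u_t(x+\xi)$ with $u_t(y)$, we find
\[
\int\pi\,|\delta_\xi u_t|^2\dd x\le4\iint K\,|u_t(x)-u_t(y)|^2\dd x\dd y .
\]
By density we may take $u_0$ bounded. Lemma~\ref{lem:twopoint} and Nash's bound give, for $t\le1$,
\[
\EE\int(1-\pi)|\delta_\xi u_t|^2\dd x\le4\|1-\pi\|_{L^d}\|e^{t\cL}(u_0^2)\|_{L^{d/(d-1)}}\lesssim\tau^{1/d}\,t^{-1/2}\|u_0\|^2 .
\]
Add the last two displays, integrate in time, and let $\eps\to0$ using \eqref{eq:budget}. For all small $\xi$ this yields
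\[
\int_0^1\EE\|\delta_\xi u_t\|^2\dd t\lesssim|\xi|^{1/(d(n+1))}\|u_0\|^2 .
\]
Hence \eqref{eq:reg} holds for $2\alpha'<1/(d(n+1))$.

\emph{Necessity.} Assume \eqref{eq:reg}, with $\alpha'\le1/2$ without loss of generality, and put $\alpha_2=\alpha'/d$. We claim that every Lipschitz $w:\T^d\to[0,1]$ satisfies
\begin{equation}\label{eq:w4}
\int w^4\dd x\lesssim\rho^{\alpha_2}\cQ_\rho(w).
\end{equation}
For a general Lipschitz $w$, we can apply \eqref{eq:w4} to $\Upsilon(2^{-j}|w|)$ and sum over $j$, as at the end of Section~\ref{sec:hardy}. This gives $\Lambda_{\rm Leb}(\rho)\gtrsim\rho^{-\alpha_2}$, as required.

To prove \eqref{eq:w4}, we may assume $\cQ_\rho(w)\le1/\rho$. For $|z|\le\rho$ we then have $\|\delta_zw\|_{L^{d/\alpha'}}\le\|\delta_zw\|^{2\alpha_2}\le\rho^{\alpha_2}$. The embedding $H^{\alpha'}\subset L^{2d/(d-2\alpha')}$ gives $\|\delta_z(wv)\|\lesssim\rho^{\alpha_2}\|v\|_{H^{\alpha'}}$. With $\eta=-\rho^2\Delta(\phi_\rho*\phi_\rho)$, it follows that
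\[
\langle wv,\eta*(wv)\rangle=\rho^2\|\nabla\phi_\rho*(wv)\|^2\lesssim\rho^{2\alpha_2}\|v\|_{H^{\alpha'}}^2 .
\]
Take $\kappa=\rho^2$ and $G(x,y)=w(x)w(y)\eta(x-y)$. The Fourier coefficients of $\eta$ are non-negative, so $G=\sum_jv_j\otimes v_j$ with $\sum_j\|v_j\|^2=\eta(0)\|w\|^2\lesssim\rho^{-d}\cQ_\rho(w)$. Let $u^j$ be the solution with datum $v_j$. By Lemma~\ref{lem:twopoint} and \eqref{eq:reg},
\[
\int_0^1\langle P_tG,G\rangle\dd t=\sum_j\int_0^1\EE\langle wu^j_t,\eta*(wu^j_t)\rangle\dd t\lesssim\rho^{2\alpha_2-d}\cQ_\rho(w).
\]
Directly from \eqref{eq:bA}, $\cE_1(G)\lesssim\rho^{-d}\cQ_\rho(w)$. Since $\int_0^1e^{-t\ell}\dd t\ge(1+\ell)^{-1}$ for $\ell\ge0$, the spectral theorem and the Cauchy--Schwarz inequality give
\[
\|G\|^4\le\cE_1(G)\int_0^1\langle P_tG,G\rangle\dd t,\qquad\text{so}\qquad\|G\|^2\lesssim\rho^{\alpha_2-d}\cQ_\rho(w).
\]
On the other hand,
\[
\|G\|^2=\int\eta(z)^2\Big(\int w^4-\tfrac12\|\delta_z(w^2)\|^2\Big)\dd z\ge\|\eta\|^2\Big(\int w^4-2\rho^2\|\nabla w\|^2\Big).
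\]
As $\|\eta\|^2$ is a positive multiple of $\rho^{-d}$, this proves \eqref{eq:w4}.
\end{proof}

\section{Analysis of the Threshold}\label{sec:threshold}
\subsection{The Conservative Regime}
We combine Nash's entropy method \cite{Nas58} with the logarithmic functional of Crippa and De~Lellis \cite{CDL08}. Pairs that visit the region where the noise is too rough are killed.

\begin{proof}[Proof of Theorem~\ref{th:criterion} ii)]
Fix $t>0$, drop the index $n$, and put $L=|\log\rho|$. All limits below are taken as $n\to\infty$, uniformly in $\kappa\le\rho^2$. Replacing $w$ by $\min(|w|,1)$, we may assume $0\le w\le1$.

Let $\tilde\sigma=\min(2w,1)\,\sigma$ and $b=\phi_\rho*\tilde\sigma$. By \eqref{eq:wsigma}, $\|\nabla b\|^2+\rho^{-2}\|\tilde\sigma-b\|^2=o(L)$. With $\mathcal M$ the Hardy--Littlewood maximal operator, define the bounded function
\[
g=1+\mathcal M|\nabla b|+\rho^{-1}|\tilde\sigma-b|\quad\text{on }\{w>1/2\},\qquad g=\rho^{-1}\quad\text{elsewhere}.
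\]
We have $\sigma=\tilde\sigma$ on $\{w>1/2\}$, and $|b(x)-b(y)|\lesssim|z|\,(\mathcal M|\nabla b|(x)+\mathcal M|\nabla b|(y))$. Hence $|\sigma(x)-\sigma(y)|\lesssim(|z|+\rho)(g(x)+g(y))$ for almost all $x,y$. For $\Theta=\log(1+|z|/\rho)$ this gives
\begin{equation}\label{eq:Theta}
\bA\nabla\Theta\cdot\nabla\Theta\lesssim\min\big(g(x)^2+g(y)^2,\ \rho^{-2}\big).
\end{equation}
Let $w'=(2w-1)_+$. Then $w'\to1$ in $H^1$, and $\|gw'\|^2=o(L)$ by the maximal inequality. Choose $\eta=\eta_n>0$ such that $\eta L\to\infty$ and $\eta\|gw'\|^2\to0$. Put $\Pi(x,y)=\eta(g(x)^2+g(y)^2)$, and let $K$ solve
\[
\partial_tK=\dv(\bA\nabla K)-\Pi K\quad\text{on }\T^{2d},\qquad K_0=f_\rho .
\]
Then $0\le K_t\le P_tf_\rho$ and $\int_0^t\iint\Pi K\le1$.

\emph{Little mass is killed.} Let $H=-\cL+\eta g^2$ and $\varphi_t=e^{-tH}1$, so that $0\le\varphi_t\le1$. By \eqref{eq:marginal}, the function $\varphi_t(x)+\varphi_t(y)-1$ is a subsolution of the equation for $K$, with initial value $1$. By duality, $\iint K_t\ge2\int\varphi_t-1$. Since $0\le w'\le1$,
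\[
\int\varphi_t\ge\langle w',e^{-tH}w'\rangle\ge\|w'\|^2-t\big(C\|\nabla w'\|^2+\eta\|gw'\|^2\big)\longrightarrow1 .
\]

\emph{The surviving mass stays near the diagonal.} Testing the equation with $\log(1+K/\rho^2)$ gives
\[
\int_0^t\iint\frac{\bA\nabla K\cdot\nabla K}{K+\rho^2}\le\iint f_\rho\log(1+f_\rho/\rho^2)\lesssim L .
\]
Next test with $\Theta$, and use the Cauchy--Schwarz inequality and \eqref{eq:Theta}:
\[
\iint K_t\Theta\le\log2+CL^{1/2}\Big(\int_0^t\iint(K+\rho^2)\,\bA\nabla\Theta\cdot\nabla\Theta\Big)^{1/2}\lesssim1+L^{1/2}(\eta^{-1}+t)^{1/2}=o(L).
\]
Thus $\iint_{\{|z|>R\}}K_t\to0$ for each $R>0$. The same holds for $P_tf_\rho$, because the mass of $P_tf_\rho-K_t\ge0$ tends to zero. For continuous $u_0$, identity \eqref{eq:fdr} now gives
\[
0\le\|u_0\|^2-\EE\|u_t\|^2\le\frac12\iint P_tf_\rho\,|\delta_zu_0|^2\longrightarrow0 .
\]
General data follow by linearity and \eqref{eq:energy}.
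\end{proof}

\subsection{Pointwise Exponents and Sharpness}
\begin{proof}[Proof of Theorem~\ref{th:threshold}]
i) Choose $h'>h$ and $s\in(2h',2)$ with $\dim_HE_h>d-2+s$. The set $E_h$ is covered by the closed sets
\[
F_n=\{x:\osc_\rho\sigma(x)\ge\rho^{h'}\text{ for all }\rho\le1/n\},\qquad n\ge8 .
\]
One of them has dimension greater than $d-2+s$. By Frostman's lemma \cite[Thm.~8.8]{Mat95}, it carries an $s$-admissible measure $\mu$. Admissibility and Fubini's theorem give, for any $f\in L^2$,
\[
\int(\osc_\rho f)^2\dd\mu=\frac12\int\fint_{B_\rho(x)}\fint_{B_\rho(x)}|f(y)-f(y')|^2\dd y\dd y'\,\mu(\mathrm dx)\lesssim\rho^{s-2}\fint_{B_{2\rho}}\|\delta_zf\|^2\dd z .
\]
Let $w$ be Lipschitz and $\rho\le1/n$. On $F_n$,
\[
\rho^{h'}|[w]_\rho|\le|[w]_\rho|\osc_\rho\sigma\le\osc_\rho(w\sigma)+\|\sigma\|_{L^\infty}\osc_\rho w .
\]
With \eqref{eq:wsigma}, these bounds give $\rho^{2h'}\int[w]_\rho^2\dd\mu\lesssim\rho^s\cQ_{2\rho}(w)$. Using \eqref{eq:tr1}, we conclude that $\Lambda_\mu(2\rho)\gtrsim\rho^{2h'-s}$. So \eqref{eq:rough} holds, and Theorem~\ref{th:criterion} i) applies.

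ii) We have $\cQ_\rho(1)\le1+\|\nabla\sigma\|^2$. Theorem~\ref{th:criterion} ii) applies with $w_n=1$.

iii) We use a version of the $\beta$-model \cite[Ch.~8]{Fri95}. Define $\ell\in(0,1/2)$ by $2^d\ell^{\,d-2+2h}=1$. Starting from a cube of side $1/2$, repeatedly replace each cube by its $2^d$ corner cubes, scaled by $\ell$. The limit set $\Gamma$ has dimension $d-2+2h$. Let $v\ne0$ be a smooth divergence free field with small support around the origin, and put
\[
b(x)=\sum_{n\ge1}\sum_{x'}n^{-1}\ell^{nh}\,v\big(\ell^{-n}(x-x')\big),
\]
where $x'$ runs over the centres of the cubes of generation $n$. The summands have disjoint supports. So $b$ is bounded and $\|\nabla b\|^2\lesssim\sum_nn^{-2}<\infty$. By ii), the noise made of $b$ and the low modes is conservative.

If $x\in\Gamma$ and $\rho$ is small, then $B_\rho(x)$ contains a cube of the construction with side comparable to $\rho$. Hence $\osc_\rho b(x)\gtrsim\rho^h/|\log\rho|$, and $\Gamma\subset E_h$. By i), the dimension of $E_h$ cannot exceed that of $\Gamma$.
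\end{proof}

\begin{remark}
Failure of global Sobolev regularity does not by itself imply dissipation. In $d=2$, add to the low modes the field $b(x)=\zeta_{1/4}(x)\sin(|x|^{-2})\,x^\perp/|x|$. Its structure function $\fint_{B_\rho}\|\delta_zb\|^2\dd z$ is of order $\rho^{2/3}$, as in Kolmogorov's law. However, there are Lipschitz functions $w_n\to1$ in $H^1$ that vanish near the origin, and $\cQ_\rho(w_n)$ stays bounded as $\rho\to0$ for each $n$. By Theorem~\ref{th:criterion} ii), this noise is conservative.
\end{remark}

\section{The Vortex Lattice}\label{sec:lattice}
We prove Theorem~\ref{th:lattice}. Constants in this section depend only on $c$ and $\gamma$. The patches are H\"older continuous, so \eqref{A1} holds. For $\gamma>1/2$ they belong to $H^1$, and Theorem~\ref{th:threshold} ii) applies.

\subsection{Non-degeneracy}
Let $N_0=\lceil3c\rceil$. We verify the condition of Remark~\ref{rem:A2} for $N=N_0$ and any $\gamma>0$, working in lattice units. For every $x$ there is a $4\times4$ block of points $k\in\Z^2$ with $|x-k|\le2\sqrt2<c$. The corresponding patches are smooth near $x$. Suppose that $(p,q)$ is orthogonal to their vectors $(\sigma_k(x),\nabla\sigma_k(x)e)$. Since $\nabla^\perp\psi(y)=-2(1+\gamma)(c^2-|y|^2)^\gamma y^\perp$ for $|y|<c$, the polynomial
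\[
(c^2-|y|^2)\,(y^\perp\cdot p+e^\perp\cdot q)-2\gamma\,(y\cdot e)(y^\perp\cdot q)
\]
vanishes at the sixteen points $y=x-k$. It has degree at most three, so it vanishes identically. Its cubic part gives $p=0$, and its constant part gives $e^\perp\cdot q=0$. What remains then gives $q=0$. Hence \eqref{A2} holds, and in particular $A^1\ge\lambda I$.

\subsection{Dissipation Uniformly in $N$}
From now on $\gamma<1/2$. On the boundary circle of a patch, $\osc_\rho\sigma\gtrsim\rho^\gamma$. Thus $\dim_HE_\gamma\ge1>2\gamma$. By the proof of Theorem~\ref{th:threshold} i), condition \eqref{eq:rough} holds for $N=N_0$. So Proposition~\ref{prop:lower} applies to this noise.

For general $N$, put $\ell=N/N_0$. The function $u^{N,\kappa}_{t/\ell^2}(x/\ell)$ solves \eqref{eq:main} on $\R^2/\ell\Z^2$, with the same $\kappa$, rescaled Brownian motions, and patches $(\nabla^\perp\psi)(N_0x-k)$. Since $2c+N_0r_0<N_0$, two points at distance less than $r_0$ never lie in different periodic copies of one patch. Therefore the matrix $\bA$ on $\{|z|<r_0\}$ does not depend on $N$, and it is $N_0^{-1}\Z^2$-periodic in $x$.

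By uniqueness, the solution $K_{1,\eps}$ of \eqref{eq:K} for $N=N_0$ has the same periodicity. It is consequently also the solution on the larger torus. So \eqref{eq:shell} holds on that torus with the same $R$ and the same constant. Using \eqref{eq:symbol} and scaling back, we obtain
\begin{equation}\label{eq:effective}
\int_{t_0}^\infty\sum_{m\in\Z^2}\min(|m|,N)^2\,\EE|\hat u^{N,\kappa}_t(m)|^2\dd t\lesssim\EE\|u^{N,\kappa}_{t_0}\|^2 .
\end{equation}
As in the proof of Theorem~\ref{th:criterion} i), this gives \eqref{eq:diss}, now uniformly in $N$.

\subsection{Homogenisation Uniformly in $\kappa$}
The solution operators are linear contractions of $L^2$. It therefore suffices to prove \eqref{eq:strong} when $|u_0|\le1$. In that case $\EE u_t^2\le1$ by Lemma~\ref{lem:twopoint}. Let $\tilde u_t=e^{t\cL}u_0=\EE u_t$. For smooth $\varphi$, variation of constants gives
\[
\langle u_t-\tilde u_t,\varphi\rangle=-\sqrt2\sum_k\int_0^t\langle u_{t'},\sigma_k\cdot\nabla e^{(t-t')\cL}\varphi\rangle\dd W^k_{t'} .
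\]
Each patch has area $O(N^{-2})$. By It\^o's isometry and the Cauchy--Schwarz inequality on each patch,
\[
\EE\langle u_t-\tilde u_t,\varphi\rangle^2\lesssim N^{-2}\int_0^t\langle A\nabla e^{t'\cL}\varphi,\nabla e^{t'\cL}\varphi\rangle\dd t'\le N^{-2}\|\varphi\|^2 .
\]
Use this bound for the $O(N)$ Fourier modes with $|m|\le\sqrt N$, and use \eqref{eq:effective} for the others. This gives, uniformly in $\kappa$,
\[
\int_0^T\EE\|u_t-\tilde u_t\|^2\dd t\lesssim(1+T)/N .
\]
For each $\kappa\in[0,1]$, classical periodic homogenisation \cite[Ch.~2]{BLP78} gives $\tilde u\to\bar u^\kappa$ in $L^2((0,T)\times\T^2)$ as $N\to\infty$. Since $A^1\ge\lambda I$, the energy estimate shows that $\kappa\mapsto\tilde u$ is Lipschitz in this norm, uniformly in $N$. The convergence is therefore uniform in $\kappa$, which proves \eqref{eq:strong}.

Finally, \eqref{eq:strong} holds for every $T$. So $\EE\|u^{N,\kappa}_t\|^2-\|\bar u^\kappa_t\|^2\to0$ in $L^1_{\rm loc}(\R_+)$, uniformly in $\kappa$. The first term is monotone in $t$, and the second is continuous in $t$ uniformly in $\kappa$. Hence the convergence holds at each $t>0$. By \eqref{eq:energy} and the energy identity for the heat equation, this is \eqref{eq:eddy}.\qed

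\appendix
\section{Proofs of the Auxiliary Inequalities}\label{app}
\begin{proof}[Proof of Lemma~\ref{lem:trace}]
For $f\ge0$, Fubini's theorem gives $\int[f]_\rho\dd\mu\lesssim\rho^{s-2}\int f$. By Poincar\'e's inequality, $|[w]_\rho-[w]_{\rho/2}|^2\lesssim\rho^2[|\nabla w|^2]_\rho$. So $\|[w]_\rho-[w]_{\rho/2}\|_{L^2(\mu)}\lesssim\rho^{s/2}\|\nabla w\|$. Summing over the radii $2^{-j}\rho$ gives \eqref{eq:tr1}. Adding the bound $[w]_\rho^2\le[w^2]_\rho$ gives \eqref{eq:tr2}.

Since also $[w]_\rho^2\lesssim\rho^{-n}\|w\|^2$, we have $\int_Ew^2\dd\mu\lesssim(\rho^s+\mu(E)\rho^{-n})\|w\|_{H^1}^2$. The choice $\rho=\frac14\mu(E)^{1/(s+n)}$ gives \eqref{eq:tr3}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:garding}]
We freeze coefficients by localising in the values of $Q$. On the finite dimensional space of quadratic forms, choose smooth functions $\vartheta_j$ with $\sum_j\vartheta_j^2=1$ and $\sum_j|\nabla\vartheta_j|^2\lesssim\eta^{-2}$, whose supports have diameter at most $\eta/2$ in operator norm. Put $w_j(x)=\vartheta_j(Q_x)$. Let $J$ be the set of $j$ for which $w_j(x_j)\ne0$ at some point $x_j\in E$.

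For $j\in J$ and $v=w_jb_k$, Plancherel's theorem gives $\int Q_{x_j}(\nabla v)\ge\eta\int|\nabla v|^2$. Moreover $|Q_x-Q_{x_j}|\le\eta/2$ on the support of $v$. Hence
\[
\frac\eta2\int|\nabla v|^2\le\int Q_x(\nabla v)\le2\int w_j^2\,Q_x(\nabla b_k)+C\int|b_k|^2|\nabla w_j|^2 .
\]
We also have $w_j^2|\nabla b_k|^2\le2|\nabla v|^2+2|b_k|^2|\nabla w_j|^2$. Now sum over $k$ and over $j\in J$. The lemma follows because $\sum_{j\in J}w_j^2=1$ on $E$ and $\sum_j|\nabla w_j|^2\lesssim\eta^{-2}|\nabla Q|^2$.
\end{proof}

\end{document}
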